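\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\hspace{-.5ex}\langle}
\newcommand{\rra}{\rangle\hspace{-.5ex}\rangle}

\title[The Milnor conjecture over local rings]{On the failure of the Milnor conjecture for symmetric bilinear forms over regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

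\begin{document}

\begin{abstract}
We show that Milnor's conjecture on symmetric bilinear forms and Morel's fibre product description of Milnor-Witt $K$-theory are false for regular local rings. The counter-example is a ramified ring in which the determinant of a generic $3\times 3$ matrix equals $2$. For infinite residue fields of characteristic $2$, we prove that both statements do hold for regular local rings containing a field and for unramified henselian regular local rings.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $R$ be a field, let $W(R)$ be its Witt ring of non-degenerate symmetric bilinear forms, and let $I^n(R)$ be the $n$-th power of the fundamental ideal. The following three maps, defined on Milnor, Witt and Milnor-Witt $K$-groups, are isomorphisms for all $n\geq 0$.
\begin{enumerate}
\item $s_n: K^M_n(R)/2 \to I^n(R)/I^{n+1}(R)$.
\item $t_n: K^W_n(R) \to I^n(R)$.
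\item $\mu_n: K^{MW}_n(R) \to K^M_n(R)\times_{I^n(R)/I^{n+1}(R)} I^n(R)$.
\end{enumerate}
For $s_n$ this is Milnor's conjecture \cite{Mil70}, proved by Kato \cite{Kat82} in characteristic $2$ and by Orlov-Vishik-Voevodsky \cite{OVV07} otherwise. For $t_n$ and $\mu_n$ see Morel \cite{Mor04}, and Carlier \cite{Car23} in characteristic $2$.

The three maps make sense for a local ring $(R,\m,F)$. Rogers-Schlichting \cite{RS23} proved that they are isomorphisms in degree $0$ whenever $F\neq \F_2$. This paper treats higher degrees when $F$ has characteristic $2$. We will see in Theorem \ref{thm:positive} that the theory over fields extends to the local rings which occur as stalks in $\A^1$-homotopy theory, provided $F$ is infinite. We will see in Theorem \ref{thm:main} that it does not extend to all regular local rings. To our knowledge, no regular counter-example to any of the three statements was known.

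\begin{remark}
The groups $K^{MW}_n(R)$, defined by generators and relations, measure the failure of homology stability for special linear groups and receive Euler classes \cite{Sch17}. Computations, on the other hand, use the target of $\mu_n$ and Morel's unramified sheaves \cite{Mor12}. The missing comparison in residue characteristic $2$ is singled out in \cite[Remark 1.1]{RS23} as the obstacle to applications in characteristic $2$ and in mixed characteristic; see also \cite[Section 2.2]{Ber26}.
\end{remark}
\vspace{1ex}

\noindent
{\bf Statement of results}.
All rings other than $K$-theory rings are commutative. For a local ring $R$, the graded ring $K^{MW}_*(R)$ has generators $[a]$, $a\in R^*$, of degree $1$ and a central generator $\eta$ of degree $-1$. The relations are
$$[a][1-a]=0\ \ (a,1-a\in R^*),\qquad [ab]=[a]+[b]+\eta[a][b],\qquad \eta h=0,$$
where $h=2+\eta[-1]$. Its quotients by $\eta$, by $h$, and by both are $K^M_*(R)$, $K^W_*(R)$ and $k_*(R)=K^M_*(R)/2$. We write $\lla a\rra=1-\la a\ra\in W(R)$. The maps above are induced by the ring homomorphism $K^{MW}_*(R)\to W(R)$ with $[a]\mapsto -\lla a\rra$ and $\eta\mapsto 1$. This homomorphism kills $h$, and it maps $K^{MW}_n(R)$ onto $I^n(R)$ because $W(R)$ is additively generated by forms of rank $1$ \cite[Proposition 3.1]{RS23}. We begin with the positive result.

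\begin{theorem}[Presentation of $I^n(R)$]
\label{thm:positive}
Let $(R,\m,F)$ be a local ring with $F$ infinite of characteristic $2$. Assume that
\begin{enumerate}
\item[(a)] $R$ is regular and contains a field, or
\item[(b)] $R$ is henselian and is a filtered colimit of smooth algebras over a discrete valuation ring of mixed characteristic $(0,2)$.
\end{enumerate}
Then $s_n$, $t_n$ and $\mu_n$ are isomorphisms for all $n\geq 0$, and $W(R)\to W(\Frac R)$ is injective.
\end{theorem}

By Popescu's theorem \cite{Pop86}, case (b) includes the henselian regular local rings with $2\in\m\setminus\m^2$. For local rings containing an infinite field of characteristic not $2$, the bijectivity of $s_n$ is due to Kerz \cite[Section 7]{Ker09}, and that of $t_n$ and $\mu_n$ to Gille-Scully-Zhong \cite{GSZ16}. For local rings in which $2$ is a unit, Jacobson \cite{Jac18} identified $I^n/I^{n+1}$ with \'etale cohomology. In our situation, the statement about $s_n$ follows quickly from the Gersten resolutions of Kerz and L\"uders-Morrow. The additional ingredient for $t_n$ and $\mu_n$ is the Vanishing Lemma of Section \ref{sec:vanishing}. The theorem and the next corollary are proved in Section \ref{sec:presentation}.

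\begin{corollary}
\label{cor:unramified}
Let $R$ be a local ring of a smooth scheme over an infinite perfect field of characteristic $2$, and let $n\geq 0$. Then $K^{MW}_n(R)$ is the intersection, inside $K^{MW}_n(\Frac R)$, of the groups $K^{MW}_n(R_\p)$ for the primes $\p$ of height $1$.
\end{corollary}

Thus, over such a field, the sheaf defined by generators and relations is Morel's unramified sheaf. Our main result says that regularity alone is not enough for Theorem \ref{thm:positive}.

\begin{theorem}[A regular counter-example]
\label{thm:main}
Let $V$ be the complete discrete valuation ring with uniformiser $2$ and residue field $\overline{\F}_2$. Let $x=(x_{ij})$ be a $3\times 3$ matrix of variables, let $z$ be a further variable, and put
$$R=V[[x,z]]/(\det x-2).$$
Then $R$ is a complete regular local ring of dimension $10$, and none of the maps
$$s_6: K^M_6(R)/2\to I^6(R)/I^7(R),\qquad t_6:K^W_6(R)\to I^6(R),$$
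$$\mu_5: K^{MW}_5(R)\to K^M_5(R)\times_{I^5(R)/I^6(R)}I^5(R)$$
is injective.
\end{theorem}

The proof occupies Section \ref{sec:example}.

\begin{remark}
Feld \cite{Fel26} showed that Gersten injectivity with finite coefficients can fail for ramified regular local rings. A class in $k_n(R)$ which dies in the fraction field does not by itself contradict Milnor's conjecture, since the corresponding form may survive in $W(R)$. We construct a non-zero class whose form vanishes in $W(R)$ itself. It arises from a differential form on the smooth locus of $\{\det x=0\}$ that does not lift to the next infinitesimal order. This is a local relative of the unramified cohomology classes of Parimala-Sridharan \cite{PS92} which do not lift to unramified quadratic forms; see the survey \cite{Aue11}.
\end{remark}

Over singular rings the failure starts earlier. Moreover, Milnor's other question, whether $\bigcap_n I^n=0$, also has a negative answer.

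\begin{proposition}
\label{prop:singular}
Let $F=\overline{\F}_2$.
\begin{enumerate}
\item For $n\geq 3$ and $R=F[x_1,...,x_n]/(x_1,...,x_n)^2$, the map $s_n$ is not injective.
\item There is a local $F$-algebra $R$ with $\bigcap_n I^n(R)\neq 0$.
\end{enumerate}
\end{proposition}

This is proved in Section \ref{sec:Kato}; the ring in part (2) is not noetherian. We do not determine the least degree in which $s_n$ fails for a regular local ring, and we do not remove the henselian hypothesis from Theorem \ref{thm:positive} (b).

\section{The Vanishing Lemma}
\label{sec:vanishing}

In this section $(R,\m,F)$ is a local ring with $F$ infinite of characteristic $2$, and we compute in $K^W_*(R)$. The elements $\la a\ra=1+\eta[a]$ are central units, and the defining relations give
$$\la ab\ra=\la a\ra\la b\ra,\qquad [ab]=[a]+\la a\ra[b],\qquad [1]=0,\qquad \la -1\ra=-1.$$
The first lemma is standard; compare \cite[Section 4]{GSZ16} and \cite[Lemma 3.6]{RS23}. We recall the proof since $2$ is not a unit.

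\begin{lemma}
\label{lem:comm}
The ring $K^W_*(R)$ is commutative, and $[a^2]=0$ for all $a\in R^*$.
\end{lemma}

\begin{proof}
Put $\phi(a)=[a][-a]$ and $C(a,b)=[a][b]-[b][a]$. If $\bar a\neq 1$ in $F$, then $-a=(1-a)/(1-a^{-1})$, and the Steinberg relations for $a$ and $a^{-1}$ give $\phi(a)=0$. For all units we have
$$\phi(ab)=\phi(a)+\la a^2\ra\phi(b)-\la a\ra C(a,b),\qquad C(a,bc)=C(a,b)+\la b\ra C(a,c).$$
If $\bar a=1$, the first equation gives $\phi(a)=\la a\ra C(a,b)$ whenever $\bar b\neq 1$. Choosing $\bar b,\bar c,\bar b\bar c\neq 1$, the second gives $\phi(a)=\phi(a)+\la b\ra\phi(a)$. So $\phi=0$, and hence $C=0$. Finally, $\phi(a)=0$ means $[a][a]=[a][-1]$, whence $[a^2]=h[a]=0$.
\end{proof}

The next proof replaces an arbitrary representation of a unit by one with unit summands, as in \cite[Lemma 3.4]{RS23} and \cite[Section 3]{GSZ16}.

\begin{lemma}
\label{lem:values}
Let $\alpha=[a_1]\cdots[a_r]$. If $b\in R^*$ is a value $\varphi(v)=\varphi(v,v)$ of the form $\varphi=\la 1,-a_1\ra\otimes\cdots\otimes\la 1,-a_r\ra$, then $\alpha[b]=0$.
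\end{lemma}

\begin{proof}
The units $b$ with $\alpha[b]=0$ form a group $G(\alpha)$. We use induction on $r$, the case $r=0$ being Lemma \ref{lem:comm}. Write $\alpha=\alpha_0[a]$ and $b=x-ay$, where $x=\varphi_0(v)$ and $y=\varphi_0(w)$ are values of the form attached to $\alpha_0$.

If $x$ and $y$ are units, they lie in $G(\alpha_0)\subset G(\alpha)$. Then $\alpha=\alpha_0[ay/x]$, so $1-ay/x\in G(\alpha)$ by the Steinberg relation, and $b\in G(\alpha)$. In general, for $t\in R^*$ we have
$$b(1-at^2)=\varphi_0(v+atw)-a\varphi_0(tv+w).$$
The two values of $\varphi_0$ on the right are $x+a^2t^2y$ and $t^2x+y$ modulo $\m$. As $x$ or $y$ is a unit, we can choose $t$ such that these two values and $1-at^2$ are units. By the first case, $b(1-at^2)$ and $1-at^2$ lie in $G(\alpha)$. Hence so does $b$.
\end{proof}

\begin{lemma}[Vanishing Lemma]
\label{lem:vanishing}
Assume that $\bar R=R/2R$ is finite over its subring of squares, and that $R$ is henselian or of characteristic $2$. Then $K^W_n(R)=0$ for $n\geq 3(d+1)$, where $d=\dim_F\Omega^1_{\bar R}\otimes F$.
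\end{lemma}

\begin{proof}
The elements $\dlog a$, $a\in R^*$, span $\Omega^1_{\bar R}\otimes F$. Given a proper subspace, every unit is therefore a product of at most two units whose $\dlog$ lies outside it. Consequently, the $K^W_0(R)$-module $K^W_{d+1}(R)$ is generated by symbols $[a_1]\cdots[a_d][b]$ for which the $\dlog a_i$ form a basis.

For such a symbol, $\bar R$ is finite, unramified and radicial over $\bar R^2[a_1,...,a_d]$, and so these two rings are equal. This says that the form $\varphi$ of Lemma \ref{lem:values} represents every element of $R$ modulo $2$. Thus $b=\varphi(v)(1+2c)$ for some $v$ and some $c\in R$. By that lemma, $K^W_{d+1}(R)$ lies in the ideal generated by the elements $[1+2c]$.

It remains to see that $[1+2c_1][1+2c_2][1+2c_3]=0$. This is clear in characteristic $2$, so let $R$ be henselian. The value of $\la 1,-1-2c_1\ra\otimes\la 1,-1-2c_2\ra$ at $(1+\lambda,\lambda,\lambda,\lambda)$ is $1+2\lambda+4c_1c_2\lambda^2$. The equation $\lambda+2c_1c_2\lambda^2=c_3$ has a solution by Hensel's lemma, and Lemma \ref{lem:values} applies once more.
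\end{proof}

\section{Presentation of $I^n(R)$}
\label{sec:presentation}

We will use the following form of the Gersten conjecture.

\begin{theorem}[Kerz, Izhboldin, L\"uders-Morrow]
\label{thm:Gersten}
Let $S$ be a local ring of a smooth scheme over an infinite field of characteristic $2$, or the henselisation of a local ring with infinite residue field of a smooth scheme over a complete discrete valuation ring of mixed characteristic $(0,2)$. Then the Gersten complex
$$0\to k_n(S)\to k_n(\Frac S)\to\bigoplus_{\operatorname{ht}\p=1}k_{n-1}(F_\p)\to\bigoplus_{\operatorname{ht}\p=2}k_{n-2}(F_\p)\to\cdots$$
is exact, where $F_\p$ is the residue field at $\p$. In the first case, the complex for $K^M_n$ is exact as well.
\end{theorem}

In the first case, the integral statement is proved in \cite[Section 7]{Ker09}. It passes to $k_n$ because Milnor $K$-groups of fields of characteristic $2$ have no $2$-torsion \cite{Izh91}. The second case is \cite[Theorem 0.2]{LM23}.

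For a local ring $R$, write $R(t)=R[t]_{\m[t]}$ and let $R^h$ be the henselisation.

\begin{lemma}
\label{lem:retract}
Let $(R,\m,F)$ be a local ring with $F$ infinite, and let $R\to S$ be a local homomorphism. Assume that $S=R(t)$, or that $R$ is henselian and $S$ is a filtered colimit of smooth $R$-algebras with residue field $F$ or $F(t)$. Then $R\to S$ induces injections on $K^{MW}_n$, $K^W_n$ and $k_n$.
\end{lemma}

\begin{proof}
If an element vanishes over $S$, then its vanishing follows from finitely many defining relations. The units and the equations occurring in them are defined over a smooth $R$-algebra $C$ mapping to $S$. It suffices to find an $R$-algebra map $C\to R$. If $S=R(t)$, we can take $C=R[t,1/g]$ with $g\notin\m[t]$ and specialise $t$. In the other case $C$ has an $F$-point, obtained by specialising $t$ if necessary, and this point lifts to $R$.
\end{proof}

Call a local domain $R$ with fraction field $K$ {\em generically detected} if the maps $k_n(R)\to k_n(K)$ and $K^W_n(R)\to W(K)$ are injective for all $n\geq 0$.

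\begin{lemma}
\label{lem:detected}
Let $R$ be a local domain with fraction field $K$.
\begin{enumerate}
\item If $R$ is generically detected, then the conclusions of Theorem \ref{thm:positive} hold for $R$.
\item If $R$ satisfies the hypotheses of Lemma \ref{lem:vanishing} and $k_n(R)\to k_n(K)$ is injective for all $n$, then $R$ is generically detected.
\item If $R$ is a filtered colimit of generically detected rings along local homomorphisms, then $R$ is generically detected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The maps $s_n$ and $t_n$ are always surjective. The first is injective because Milnor's conjecture holds for $K$, and the second by assumption. The case $n=0$ shows that $W(R)\to W(K)$ is injective. Given a point $(c,\psi)$ of the target of $\mu_n$, lift $c$ to $K^{MW}_n(R)$. The image of the lift differs from $\psi$ by an element of $I^{n+1}(R)$, which we correct by an element of $\eta K^{MW}_{n+1}(R)$. So $\mu_n$ is surjective. An element of its kernel has the form $\eta\delta$ with $t_{n+1}(\delta)=0$. Then $\delta$ is a multiple of $h$, and $\eta\delta=0$.

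(2) Let $\xi\in K^W_n(R)$ vanish in $W(K)$. By Milnor's conjecture for $K$, its class in $k_n(R)$ is zero. So $\xi=\eta\xi_1$, and $\xi_1$ again vanishes in $W(K)$. Repeating this, we find $\xi\in\eta^rK^W_{n+r}(R)$ for every $r$. Hence $\xi=0$ by Lemma \ref{lem:vanishing}.

(3) Let $R=\varinjlim R_i$, and let $\p_i$ be the kernel of $R_i\to R$. Then $K=\varinjlim (R_i)_{\p_i}$. The functors involved commute with filtered colimits. An element dying over $K$ thus comes from an element over some $R_i$ which dies over $(R_i)_{\p_i}$, and hence over $\Frac R_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
We show that $R$ is generically detected. By Lemma \ref{lem:retract}, it is enough to do this for $R(t)$ in case (a) and for $R(t)^h$ in case (b).

In case (a), Popescu's theorem writes $R$ as a filtered colimit of local rings $R_i$ of smooth $\F_2$-schemes. Each $R_i(t)$ is a local ring of a smooth $\F_2(t)$-scheme and is finite over its squares. We conclude by Theorem \ref{thm:Gersten} and Lemma \ref{lem:detected} (2) and (3).

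In case (b), the base is the filtered union of its intersections $V$ with finitely generated subfields of its fraction field. Each $V$ is a discrete valuation ring whose residue field has finite transcendence degree over $\F_2$ and so is finite over its squares. Using Lemma \ref{lem:detected} (3) twice, we are reduced to a ring $S=\mathcal{O}^h_{X,y}$, where $X$ is smooth over such a $V$ and $y$ is a point of the special fibre with infinite residue field. The ring $S/2S$ is finite over its squares. Let $S_1$ be the corresponding henselian local ring of $X\times_V\hat V$. Since $V$ has characteristic $0$, the map $V\to\hat V$ is regular, and $S_1$ is a filtered colimit of smooth $S$-algebras with the same residue field as $S$. By Lemma \ref{lem:retract} and Theorem \ref{thm:Gersten}, the maps $k_n(S)\to k_n(S_1)\to k_n(\Frac S_1)$ are injective. So Lemma \ref{lem:detected} (2) applies to $S$.
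\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unramified}]
Let $K=\Frac R$. By Theorems \ref{thm:positive} and \ref{thm:Gersten}, the groups in question embed in $K^{MW}_n(K)$. We claim that an element $\psi\in I^r(K)$ lying in every $W(R_\p)$ lies in $I^r(R)$. Since the graded Witt ring of $R_\p$ embeds in that of $K$, we have $\psi\in I^r(R_\p)$. The class of $\psi$ in $k_r(K)$ is therefore unramified and comes from $k_r(R)$. After subtracting an element of $I^r(R)$, we have $\psi\in I^{r+1}(K)$. The claim follows by descending induction, as $I^r(K)=0$ for large $r$ by Lemma \ref{lem:vanishing}.

Now let $\xi$ lie in the intersection. Its image in $K^M_n(K)$ comes from $K^M_n(R)$, so we may assume that this image is zero. By the claim, $\xi$ then maps into $I^{n+1}(R)$. Hence $\xi$ comes from $\eta K^{MW}_{n+1}(R)$.
\end{proof}

\section{Kato's invariant}
\label{sec:Kato}

For an $\F_2$-algebra $S$ with subring of squares $S^2$, put $Q(S)=S\otimes_{S^2}S$. For $a\in S$ we write
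$$a=a\otimes 1,\qquad a'=1\otimes a,\qquad Da=a+a',$$
so that $a'^2=a^2$. Let $J\subset Q(S)$ be the kernel of multiplication, and let $\sigma$ be the involution exchanging the factors.

Suppose that $S$ has a $2$-basis $y_1,...,y_d$, that is, the squarefree monomials in the $y_i$ form a basis over $S^2$. This holds for polynomial rings over a perfect field, for their localisations and henselisations, and for power series rings. Then $Q(S)$ is a free $S$-module on the squarefree monomials in the $y_i'$, and also on those in the $Dy_i$. The ideal $J^n$ is spanned by the latter monomials of degree $\geq n$. Thus $J^n/J^{n+1}=\Omega^n_S$, with $Da$ corresponding to $da$. We call the class in $\Omega^n_S$ of an element of $J^n$ its {\em leading term}. Since $\sigma$ fixes the $Dy_i$,
\begin{equation}
\label{eqn:sigma}
(1+\sigma)J^n\subset J^{n+1},\quad\text{and $1+\sigma$ induces $d$ on leading terms.}
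\end{equation}

For fields, the following homomorphism is the one used by Kato \cite{Kat82}; see also \cite{Dot24}. The presentation in \cite{RS23} lets us define it for local rings.

\begin{lemma}
\label{lem:kappa}
Let $R$ be a local ring with residue field $F\neq\F_2$ of characteristic $2$. There is a natural ring homomorphism
$$\kappa:W(R)\to Q(R/2R),\qquad \la a\ra\mapsto a^{-1}a',$$
and $\kappa(I^n(R))\subset J^n$. If $R/2R$ has a $2$-basis, then the image under $\kappa$ of $\xi\in K^{MW}_n(R)$ has leading term $\dlog\xi$.
\end{lemma}

\begin{proof}
By \cite[Corollary 1.5]{RS23}, the group $W(R)$ is generated by the $\la a\ra$ subject to $\la a^2b\ra=\la b\ra$, $\la a\ra+\la -a\ra=0$ and $\la a\ra+\la b\ra=\la a+b\ra+\la ab(a+b)\ra$ for units $a,b,a+b$. The first two relations are clearly respected. After multiplication by $ab(a+b)$, the third becomes
$$(a'b+ab')(a+b)=(a'+b')(ab+a'b'),$$
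which holds since $a'^2=a^2$ and $b'^2=b^2$. The rest follows from $\kappa\lla a\rra=a^{-1}Da$.
\end{proof}

\begin{lemma}
\label{lem:products}
Let $(R,\m,F)$ be a local ring of characteristic $2$, and let $y,x_1,...,x_r\in\m$ with $x_iy=0$ for all $i$. Then in $W(R)$ we have
$$\lla 1+x_1\rra\cdots\lla 1+x_r\rra\lla 1+y\rra=\lla 1+x_1\cdots x_r\rra\lla 1+y\rra.$$
\end{lemma}

\begin{proof}
For $x\in\m$ with $xy=0$, let $\beta(x)\in W(R)$ be the class of the form with Gram matrix $\left(\begin{smallmatrix}x&1\\1&y\end{smallmatrix}\right)$. By \cite[Proposition 3.1 (2)]{RS23}, we have $\beta(x)=\lla 1+x\rra\lla 1+y\rra$. We claim that $\beta$ is additive. Let $e_i,f_i$ be the standard basis of the form defining $\beta(x_i)$, $i=1,2$. In the orthogonal sum, $e_1+e_2$ and $f_1$ span the form defining $\beta(x_1+x_2)$. The complement has rank $2$ and contains the unimodular isotropic vector $f_1+f_2+y(e_1+e_2)$. It is therefore metabolic, which proves the claim.

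Now multiply the identity $\lla ab\rra=\lla a\rra+\lla b\rra-\lla a\rra\lla b\rra$, for $a=1+x_1$ and $b=1+x_2$, by $\lla 1+y\rra$. Additivity and $2W(R)=0$ give the case $r=2$. The general case follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:singular}]
(1) By Lemma \ref{lem:products} with $y=x_n$, the symbol $\{1+x_1,...,1+x_n\}$ lies in the kernel of $s_n$. Its image under $\dlog$ in $\Omega^n_R\otimes F=\Lambda^n(\m/\m^2)$ is $dx_1\wedge\cdots\wedge dx_n\neq 0$.

(2) For $r\geq 2$, let $A_r=F[x_{r1},...,x_{rr}]/(x_{r1}^2,...,x_{rr}^2)$ and $z_r=x_{r1}\cdots x_{rr}$. Let $A$ be the direct sum of $F$, a square zero line $Fy$, and the maximal ideals of the $A_r$, where products between distinct summands other than $F$ are zero. The differences $z_r-z_2$ span an ideal. Let $R$ be the quotient by it, and let $z\in R$ be the common image of the $z_r$. By Lemma \ref{lem:products}, the element $\lla 1+z\rra\lla 1+y\rra$ lies in $I^{r+1}(R)$ for every $r$. Here $Q(R)=R\otimes_FR$, and the image of this element under $\kappa$ is a unit times $Dz\,Dy=z\otimes y+y\otimes z\neq 0$.
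\end{proof}

\section{A regular ring with $K_5^{MW}\ncong K_5^M\times_{I^5/I^6}I^5$}
\label{sec:example}

Let $F=\overline{\F}_2$. We name the columns of the matrix $x$ by $a$, $b$, $c$, so that its $i$-th row is $(a_i,b_i,c_i)$. Put
$$f=\det x=a_1m_1+b_1m_2+c_1m_3,$$
$$m_1=b_2c_3-b_3c_2,\qquad m_2=c_2a_3-c_3a_2,\qquad m_3=a_2b_3-a_3b_2.$$
The torus $\mathbb{G}_m^6$ acts by scaling rows and columns. We say that a function, a differential form or an element of $Q$ has {\em weight $n$} if the torus acts on it as it does on $f^n$. Let $\Sigma\cong\A^4_F$ be the space of matrices with $c_3=1$ and $c_1=c_2=a_3=b_3=0$. On $\Sigma$ we have
$$m_1=b_2,\qquad m_2=a_2,\qquad f=a_1b_2+b_1a_2.$$
Scaling the first two rows and columns preserves $\Sigma$. So a form of weight $1$, restricted to $\Sigma$, is homogeneous of degree $2$, where differentials have degree $1$.

We first prove, in Proposition \ref{prop:nolift}, that a certain differential form does not lift to $Q$. We then show that it would lift if Theorem \ref{thm:main} were false.

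Let $O=F[x]/(f)$ and $L=\Frac O$. Over $L$, the columns satisfy a unique linear relation, which we write in two ways as $a=sb+tc$ and $b=pa+qc$. This gives two polynomial rings in $8$ variables between $O$ and $L$,
$$S_1=F[s,t,b_i,c_i],\qquad S_2=F[p,q,a_i,c_i].$$
We put $S_{12}=S_1[1/s]=S_2[1/p]$. Since $s=1/p$ and $t=q/p$, in $Q(S_{12})$ we have
\begin{equation}
\label{eqn:change}
\begin{array}{lll}
s=p^{-1},&\quad t=p^{-1}q,&\quad b_i=pa_i+qc_i,\\[.5ex]
s'=p^{-2}p',&\quad t'=p^{-2}p'q',&\quad b_i'=p'a_i'+q'c_i'.
\end{array}
\end{equation}
Let $\rho:S_1\to F[s,b_1,b_2]$ send $c_3$ to $1$ and $c_1,c_2,b_3,t$ to $0$. It parametrises the matrices in $\Sigma$ with $a=sb$.

\begin{lemma}
\label{lem:charts}
Let $v_1\in Q(S_1)$ and $v_2\in Q(S_2)$ have weight $1$, and assume that $v_1-v_2\in J^5\subset Q(S_{12})$. Then the monomial $s'b_1b_2$ has coefficient $0$ in $\rho(v_1)$.
\end{lemma}

\begin{proof}
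Throughout, $\{i,j,l\}=\{1,2,3\}$. The monomials of weight $1$ in $S_1$ are $sb_ib_jc_l$ and $tc_ic_jb_l$. An $F$-basis of the weight $1$ part of $Q(S_1)$ is obtained by priming any of the four factors in these monomials. Let $\alpha_l$ and $\lambda_l$ be the coefficients in $v_1$ of $s'b_ib_jc_l$ and $s'b_ib_jc_l'$. We have to show that $\alpha_3+\lambda_3=0$.

The monomials of weight $1$ in $S_{12}$ are $pa_ia_jc_l$, $qa_lc_ic_j$ and $p^{-1}q^2c_1c_2c_3$. Hence the weight $1$ part of $J^5\subset Q(S_{12})$ has the basis
$$\tau_0=p^{-2}q\,Dp\,Dq\,Dc_1\,Dc_2\,Dc_3,\qquad \tau_l=p^{-1}Dp\,Dq\,Da_l\,Dc_i\,Dc_j.$$
Write $v_1-v_2=\tau$ with $\tau=\gamma_0\tau_0+\cdots+\gamma_3\tau_3$. Expand both sides in monomials in $p^{\pm1},q,a_i,c_i$ and the primed variables $p',q',a_i',c_i'$, the latter occurring at most once. No negative power of $p$ occurs in $v_2$. From (\ref{eqn:change}) we read off the following coefficients.
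$$\renewcommand\arraystretch{1.3}
\begin{array}{l|c|c}
\text{monomial}&\text{in }v_1&\text{in }\tau\\ \hline
p^{-1}q\,q'\,c_1c_2c_3&0&\gamma_0\\
p^{-2}q^2p'\,c_1c_2c_3&\alpha_1+\alpha_2+\alpha_3&\gamma_0\\
p^{-1}q\,p'\,a_lc_ic_j&\alpha_i+\alpha_j&\gamma_l\\
p^{-1}q\,p'\,a_ic_jc_l'&\lambda_l&\gamma_i
\end{array}$$
Indeed, in the first line $q'$ could only come from $t'$, which also contributes $p'$. In the other lines there is no $q'$, so neither $t'$ nor the term $q'c_l'$ of $b_l'$ contributes, and $p'$ has to come from $s'$.

The two columns agree. The first three lines give $\alpha_3=\gamma_3$. The last gives $\lambda_3=\gamma_1=\lambda_2=\gamma_3$. Thus $\alpha_3+\lambda_3=0$.
\end{proof}

\begin{proposition}
\label{prop:nolift}
Let $\theta$ be a rational $2$-form of weight $1$ on $\A^9_F$ such that $m_1c_3\theta$ is polynomial and
$$d\theta|_\Sigma=db_1\wedge\dlog b_2\wedge da_2.$$
Then there is no element $\tilde\omega\in J^3\subset Q=Q(F[x])$ of weight $2$ such that
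$$Df\cdot\tilde\omega\in fQ+J^6$$
and such that its leading term $\omega$ satisfies $m_1c_3(\omega-df\wedge\theta)\in f\,\Omega^3_{F[x]}$.
\end{proposition}

\begin{proof}
Assume that $\tilde\omega$ exists. Let $m$ be a $2\times2$ minor of $x$. After inverting $m$, we can use $f$ as a coordinate in place of the complementary entry of $x$. Write $\tilde\omega=\omega_0+Df\cdot\omega_1$, where $\omega_0\in J^3$ and $\omega_1\in J^2$ are combinations of monomials in the $D$'s of the other eight coordinates. Since $(Df)^2=0$, the hypothesis gives $\omega_0\in fQ+J^5$. So
$$\tilde\omega\equiv Df\cdot\omega_1\mod fQ+J^5.$$
This congruence determines $\omega_1$ modulo $(f,Df)+J^4$. As $Q(O[1/m])$ is the quotient of $Q[1/m]$ by $(f,Df)$, it determines an element $u$ of $J^2/J^4$ over $O[1/m]$. The same uniqueness holds after localising at $(f)$. Hence the image of $u$ over $L$ is independent of $m$ and has weight $1$. Its leading term is $\theta|_O$, because $df\wedge:\Omega^2_L\to\Omega^3_{F[x]}\otimes L$ is injective.

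If $m$ is one of the three minors formed from the columns $b$ and $c$, then $O[1/m]=S_1[1/m]$ by Cramer's rule. These minors have no common factor in $S_1$, and $J^2/J^4$ is a free module over $S_1$. So $u$ is represented by an element $u_1\in J^2\subset Q(S_1)$, which we can take to be of weight $1$. In the same way, the columns $a$ and $c$ give a representative $u_2\in Q(S_2)$ of weight $1$, and $u_1-u_2\in J^4\subset Q(S_{12})$.

By (\ref{eqn:sigma}), the elements $v_i=(1+\sigma)u_i\in J^3$ satisfy the hypothesis of Lemma \ref{lem:charts}, and $v_1$ has leading term $d\theta|_O$. As $\rho(a_2)=sb_2$, the leading term of $\rho(v_1)$ is $db_1\wedge db_2\wedge ds$. In three variables $J^4=0$, so $\rho(v_1)=Db_1\,Db_2\,Ds$. Here $s'b_1b_2$ has coefficient $1$, contradicting Lemma \ref{lem:charts}.
\end{proof}

We turn to mixed characteristic. Let $P$ and $P_T$ be the henselisations of $V[x,z]$ and $V[x,z,T]$ at the closed points where $2$ and all variables vanish. Theorem \ref{thm:Gersten} applies to both. Let $K$ and $K_T$ be their fraction fields, and put
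$$\eps=1+z,\qquad N=2-f,\qquad R_0=P/NP.$$
Let $r_0,r_1:P_T\to P$ be the $P$-algebra maps with $r_0(T)=0$ and $r_1(T)=N$. They agree modulo $N$. The elements $m_1$ and $c_3$ are prime in $P$, in $P_T$ and in their reductions modulo $2$, since the quotients are henselisations of normal local domains.

\begin{lemma}
\label{lem:w}
There is $w\in k_3(K)$ whose residues at the primes of height $1$ of $P$ are
$$\partial_{m_1}w=\{1-\eps f,\,m_2/c_3\},\qquad \partial_{c_3}w=\{1-\eps f,\,b_3\},$$
and zero at all other primes.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:Gersten}, we need to check that these residues form a cocycle. On $\{m_1=0\}$, the identity $a_3m_1+b_3m_2+c_3m_3=0$ gives
$$g:=m_2/c_3=-m_3/b_3,\qquad f=g\cdot(b_1c_3-c_1b_3).$$
So, away from $E=\{b_3=c_3=0\}$, the function $g$ is regular and its zeros lie in $\{f=0\}$. At the generic point of $E$ in $\{m_1=0\}$, the element $b_3$ is a uniformiser and $m_3$ is a unit. Thus $g$ has a simple pole along $E$, which cancels the divisor of $b_3$ on $\{c_3=0\}$. The sum of the two divisors is therefore supported in $\{f=0\}$, where the unit $1-\eps f$ equals $1$.
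\end{proof}

\begin{lemma}
\label{lem:y}
The element $y=\{1-fT,\,\eps f\}\cdot w\in k_5(K_T)$ lies in $k_5(P_T)$, and $r_0(y)=r_1(y)=0$ in $k_5(P)$.
\end{lemma}

\begin{proof}
Let $\p\subset P_T$ be a prime of height $1$. If $f\in\p$, then $w$ is unramified at $\p$ and $1-fT\equiv1$, so $\partial_\p y=0$. If $f\notin\p$, then $\partial_\p y=\{1-fT,\eps f\}\,\partial_\p w$. This vanishes by Lemma \ref{lem:w} and the Steinberg relation $\{\eps f,1-\eps f\}=0$. Hence $y\in k_5(P_T)$ by Theorem \ref{thm:Gersten}.

The localisation of $P_T$ at $\ker r_i$ is a discrete valuation ring containing $K$. Specialising at it, we see that the image of $r_i(y)$ in $k_5(K)$ is $\{1-f\,r_i(T),\eps f\}\cdot w$. This is zero, because the first entry is $1$ for $i=0$ and is
$$1-f(2-f)=(1-f)^2$$
for $i=1$. We conclude by the injectivity of $k_5(P)\to k_5(K)$.
\end{proof}

The class $w$ is unramified at $(2)$. Let $\bar w$ be its specialisation to the fraction field of $\bar P=P/2P$, and put $\Theta=\dlog\bar w$. For a differential form $B$ in the variables $x,z$, write $B=B^x+dz\wedge B^z$, where $B^x$ and $B^z$ do not involve $dz$.

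\begin{lemma}
\label{lem:theta}
The form $m_1c_3\Theta$ is regular on $\bar P$. Expand it as a power series, and let $\theta_0$ be the resulting weight $1$ part of $\Theta^z|_{z=0}$. Then $\theta_0$ satisfies the hypotheses of Proposition \ref{prop:nolift}.
\end{lemma}

\begin{proof}
Apply the relation $\partial\circ\partial=0$ in the Gersten complex of $P$ to $\{2\}w$, at the primes of height $2$ containing $2$. It shows that the residues of $\bar w$ on $\bar P$ are given by the formulas of Lemma \ref{lem:w}. If $\pi$ is a prime element of $\bar P$, then $\Theta-\dlog\pi\wedge\beta$ is regular at $\pi$ for every regular form $\beta$ that restricts to $\dlog\partial_\pi\bar w$. Consequently, both
$$m_1c_3\,\Theta\qquad\text{and}\qquad m_2c_3\,\bigl(\Theta-\dlog m_1\wedge\dlog(1-\eps f)\wedge\dlog(m_2/c_3)\bigr)$$
are regular on $\bar P$. The coefficient of $dz$ in $\dlog(1-\eps f)$ at $z=0$ is $f/(1-f)$, with weight $1$ part $f$. It follows that
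$$m_1c_3\,\theta_0\qquad\text{and}\qquad m_2c_3\,\bigl(\theta_0-f\dlog m_1\wedge\dlog(m_2/c_3)\bigr)$$
are polynomial forms. On $\Sigma$ we have
$$f\dlog m_1\wedge\dlog(m_2/c_3)=a_1\,db_2\wedge\dlog a_2+b_1\dlog b_2\wedge da_2.$$
So $\theta_0|_\Sigma-b_1\dlog b_2\wedge da_2$ has poles only along $b_2=0$, and also only along $a_2=0$. It is thus a polynomial $2$-form, homogeneous of degree $2$. Such a form has constant coefficients and is closed. Hence $d\theta_0|_\Sigma=db_1\wedge\dlog b_2\wedge da_2$.
\end{proof}

Choose a lift $Y\in K^{MW}_5(P_T)$ of $y$. By Lemma \ref{lem:y}, we can write
\begin{equation}
\label{eqn:delta}
r_1Y-r_0Y=\eta\delta+h\zeta,\qquad \delta\in K^{MW}_6(P),\quad \zeta\in K^{MW}_5(P).
\end{equation}

\begin{proposition}
\label{prop:nonzero}
The image of $\eta\delta$ in $K^{MW}_5(R_0)$ does not lie in $\eta^2K^{MW}_7(R_0)$.
\end{proposition}

\begin{proof}
Units and Steinberg relations lift along $P\to R_0$. So $K^{MW}_*(P)\to K^{MW}_*(R_0)$ is surjective, and its kernel is the two-sided ideal generated by the $[1+Ng]$, $g\in P$. Replacing $N$ by $T$ in these generators shows that every element of the kernel has the form $r_1Z-r_0Z$. If the proposition is false, there are therefore $\delta_1\in K^{MW}_7(P)$ and $Z\in K^{MW}_5(P_T)$ with
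\begin{equation}
\label{eqn:Z}
r_1Z-r_0Z=\eta\delta-\eta^2\delta_1.
\end{equation}
For $X\in K^{MW}_5(P_T)$, write $\dlog X=A+dT\wedge B$ in $\Omega^5_{P_T/V}$, where $A$ and $B$ do not involve $dT$. Let $B_X\in\Omega^4_{P/V}$ be obtained from $B$ by putting $T=0$.

We first compute $B_Z$. By (\ref{eqn:Z}), we have $r_1Z=r_0Z$ in $K^M_5(P)$. Applying $\dlog$ in characteristic $0$ and using $dN=-df$, we find $df\wedge B_Z\equiv0$ modulo $N$. So $B_Z^z$ is a cocycle of degree $3$ in the Koszul complex, over $R_0$, of the nine partial derivatives of $f$. These are the $2\times2$ minors up to sign. The ideal they generate in $R_0$ contains $2=f$. Its quotient is a henselisation of the product of the $z$-line with the variety of matrices of rank $\leq1$ over $F$, and has dimension $6$. As $R_0$ is regular of dimension $10$, the ideal has grade $4$, and the Koszul complex is exact in degree $3$ \cite[Theorem 17.4]{Eis95}. Hence, for some regular $2$-form $\varphi$ not involving $dz$,
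\begin{equation}
\label{eqn:BZ}
B_Z^z\equiv df\wedge\varphi\mod(2,f).
\end{equation}

From now on we work modulo $2$. We have $\dlog Y=\dlog(1-fT)\wedge\dlog(\eps f)\wedge\Theta$, so that $B_Y=(df+f\dlog\eps)\wedge\Theta$. Therefore
\begin{equation}
\label{eqn:BY}
m_1c_3\,B_Y^z\equiv df\wedge m_1c_3\,\Theta^z\mod f.
\end{equation}

Put $X=Y-Z$. By (\ref{eqn:delta}) and (\ref{eqn:Z}), we have $r_1X-r_0X=h\zeta+\eta^2\delta_1$, and this element maps into $I^7(P)$. By Lemma \ref{lem:kappa}, we can write $\kappa(X)=\tilde A+DT\cdot\tilde B$, where $\tilde A\in J^5$ and $\tilde B\in J^4$ do not involve $DT$, and $r_0\tilde B$ has leading term $B_X$. The maps $r_0$ and $r_1$ agree modulo $f$ on coefficients, while $r_0(DT)=0$ and $r_1(DT)=Df$. It follows that
$$Df\cdot r_0\tilde B\in fQ(\bar P)+J^7.$$
In $r_0\tilde B$, take the coefficient of $Dz$, put $z=0$, expand as a power series in $x$, and let $\tilde\omega$ be the part of weight $2$. Then $\tilde\omega\in J^3\subset Q(F[x])$. Since $f$ and $Df$ have weight $1$ and involve neither $z$ nor $Dz$, we have $Df\cdot\tilde\omega\in fQ(F[x])+J^6$.

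Let $\varphi_1$ be the weight $1$ part of $\varphi|_{z=0}$, and put $\theta=\theta_0+\varphi_1$. By (\ref{eqn:BZ}) and (\ref{eqn:BY}), the leading term $\omega$ of $\tilde\omega$ satisfies $m_1c_3(\omega-df\wedge\theta)\equiv0$ modulo $f$. The polynomial $2$-form $\varphi_1|_\Sigma$ is homogeneous of degree $2$, hence closed. By Lemma \ref{lem:theta}, the form $\theta$ thus satisfies the hypotheses of Proposition \ref{prop:nolift}, and the existence of $\tilde\omega$ contradicts that proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The element $N$ is not in the square of the maximal ideal of $P$. So $R_0$ is a regular local ring of dimension $10$, and $R$ is its completion. Since $r_0$ and $r_1$ agree modulo $N$, equation (\ref{eqn:delta}) gives
$$\eta\delta=-h\zeta\quad\text{in }K^{MW}_5(R_0).$$
As a multiple of $\eta$, this element vanishes in $K^M_5(R_0)$. As a multiple of $h$, it vanishes in $W(R_0)$. It is non-zero by Proposition \ref{prop:nonzero}, so $\mu_5$ is not injective for $R_0$.

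The elements $\delta$ and $\eta\delta$ have the same image in $W(R_0)$, namely zero. If the class of $\delta$ in $k_6(R_0)$ were zero, then $\delta$ would lie in $\eta K^{MW}_7(R_0)+hK^{MW}_6(R_0)$. As $\eta h=0$, this would put $\eta\delta$ in $\eta^2K^{MW}_7(R_0)$, contrary to Proposition \ref{prop:nonzero}. So $\delta$ defines non-zero elements in the kernels of $s_6$ and $t_6$.

Finally, $R_0$ is excellent and henselian. By Popescu's theorem, its completion $R$ is a filtered colimit of smooth $R_0$-algebras. By Lemma \ref{lem:retract}, the three elements remain non-zero over $R$.
\end{proof}

\end{document}
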